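\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\DeclareMathOperator{\dist}{dist}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\ve{\varepsilon}
\def\E{\mathbb E}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\tprod{\mathop{\overleftarrow{\prod}}}
\allowdisplaybreaks

\begin{document}

\title[The Anderson-Bernoulli model in two dimensions]
{A Wegner estimate for the Anderson-Bernoulli model in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Anderson-Bernoulli model on $\mathbb Z^2$, with unequal hopping in the two directions, has a bounded density of states in the central part of the band for every sufficiently small coupling. The proof uses neither localization nor any arithmetic property of the coupling.
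\end{abstract}
\maketitle

\section*{\bf 0. Introduction}

Consider on $\ell^2(\mathbb Z^2)$ the operator
\begin{align}\label{0.1}
(H\psi)(n,j)={}&\psi(n+1,j)+\psi(n-1,j)\\
&+t\psi(n,j+1)+t\psi(n,j-1)+\lambda V_{n,j}\psi(n,j),\nonumber
\end{align}
where the $V_{n,j}$ are independent and equal to $\pm1$ with probability $\frac12$. Let $\mathcal N(E)$ be its integrated density of states (IDS).

For $t=0$ we have the one-dimensional Anderson-Bernoulli model. Its IDS is H\"older continuous \cite{CKM,SVW}, with an exponent that tends to $1$ inside the band as $\lambda\to0$ \cite{B1}. Bourgain \cite{B2} showed that it is $C^k$ there for a class of small algebraic $\lambda$, by means of the expansion theorem of \cite{BY}. H\"older continuity is also known on strips \cite{KLS}.

Much less is known in higher dimension. If the single-site law has a bounded density, then $\mathcal N$ is Lipschitz by Wegner's estimate \cite{W}. That argument does not apply to Bernoulli variables, for which the general bound is the log-H\"older continuity of Craig and Simon \cite{CS}. Following Bourgain and Kenig \cite{BK}, localization has been proved near the spectral edge \cite{DS,LZ,LLZ} and at large coupling \cite{Li}, using unique continuation and Sperner's lemma as a substitute for Wegner's estimate. See also \cite{I} for potentials with many values. We know of no published H\"older bound in the bulk of the spectrum. We prove the following.

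\medskip
\noindent{\bf Theorem.} {\it Let $0<t<1$ and $\delta>0$. There is $\lambda_0=\lambda_0(t,\delta)>0$ such that for all $0<|\lambda|<\lambda_0$
\be\label{0.2}
|\mathcal N(E)-\mathcal N(E')|\le \exp(|\lambda|^{-1/9})\,|E-E'|\quad\text{if } |E|,|E'|\le 2-2t-\delta .
\ee}

The hopping $t$ is fixed and may be close to $1$, so the model is not a perturbation of decoupled chains. The energies are those between the two van Hove singularities. We do not treat $t=1$ or the rest of the spectrum, and we do not settle the one-dimensional conjecture of \cite{B2}; see \S5.

As in \cite{B2}, the source of regularity is a spectral gap at high frequency. In \cite{B2} the gap comes from a diophantine property of $\lambda$. Here it comes from an exact relation. Changing the potential at two sites of the plane, in opposite directions, produces a translation in a subgroup $SL_2\ltimes\text{Heisenberg}$ of the symplectic group. An argument of relative property (T) type then gives a gap that is uniform in $\lambda$ (\S1). Thus averaging over $V$ gains a constant factor near each site where the solution is large. In \S2 we show that such sites are numerous. In \S\S3--4 this gain pays for separating a region from the rest of the lattice.

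Let us fix the notation and state two known results. Assume $\lambda>0$ small and $|E|\le2-2t-\delta$, and put $L=\log\frac1\lambda$. Constants $c,C$ depend only on $t,\delta$. We call $\{n\}\times\mathbb Z$ a \emph{slice} and $\mathbb Z\times\{j\}$ a \emph{row}. The ball $B(x,r)$ is taken in the sup norm, and $\mathbf e_1,\mathbf e_2$ are the unit vectors. We use the equation
\be\label{0.3}
\psi(x+\mathbf e_1)+\psi(x-\mathbf e_1)+t\psi(x+\mathbf e_2)+t\psi(x-\mathbf e_2)=(E-q_x)\psi(x).
\ee
Let $J$ be a finite interval. The Cauchy data $\xi=(\psi(n_0,\cdot),\psi(n_0-1,\cdot))|_J$ determine $\psi$ on the triangle $\Delta$ of sites $(n,j)$ with $n\ge n_0$ and $[j-(n-n_0),j+(n-n_0)]\subset J$. On $\mathbb R^{2|J|}$ put
$$
\omega((p_1,p_2),(p_1',p_2'))=p_1\cdot p_2'-p_2\cdot p_1',\qquad \tau_v^a\xi=\xi+a\,\omega(\xi,v)v .
$$
For $x\in\Delta$ define $e_x$ by $\psi(x)=\omega(\xi,e_x)$, where $\psi$ solves \eqref{0.3} with $q=0$. To a potential $q$ we associate $g=\tprod_{x\in\Delta}\tau_{e_x}^{q_x}$, with later slices written to the left. If $g_n$ is the product over the slices before $n$, the solution with potential $q$ is $\psi(x)=\omega(g_n\xi,e_x)$ for $x$ in slice $n$. Put $v_x=g_n^{-1}e_x$. Replacing $q_x$ by $q_x+a$ multiplies $g$ on the right by $\tau_{v_x}^a$. Solving \eqref{0.3} from the data $v_x$ shows that, for every $q$,
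\be\label{0.4}
\begin{gathered}
\omega(v_{x+\mathbf e_1},v_x)=1,\qquad \omega(v_{x+2\mathbf e_1\pm\mathbf e_2},v_x)=-t,\\
\omega(v_{n,j},v_{n',j'})=0\quad\text{if }|j-j'|\ge|n-n'| .
\end{gathered}
\ee

Let $\pi$ be the tensor square of the metaplectic representation. It is a unitary representation of the symplectic group on $L^2(\mathbb C^J)$. Write $\Phi_v=\Phi_v'+i\Phi_v''$, where $\Phi'_v,\Phi''_v$ quantize $\omega(\cdot,v)$ in the two factors, and put $\Phi_x=\Phi_{e_x}$. We normalize so that $\Phi_{n_0,j}$ is multiplication by $\phi_j$ and $\pi(\tau_v^a)=e^{-ia|\Phi_v|^2}$. The matrix $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ on one row then corresponds, up to a phase, to the unitary operator
\be\label{0.5}
Ff(\phi')=\int_{\mathbb C} e^{-2i\Re(\bar\phi'\phi)}f(\phi)\,\frac{d\phi}\pi .
\ee
We have $\pi(g)\Phi_v\pi(g)^{-1}=\Phi_{gv}$, and $\Phi_v,\Phi_{v'}$ commute if $\omega(v,v')=0$.

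\begin{proposition}[\cite{Ho,Hor}]\label{P1}
Let $\mathcal S$ be the semigroup of complex symplectic matrices $g$ with $i\omega(\overline{g\xi},g\xi)\ge i\omega(\bar\xi,\xi)$ for all complex $\xi$. Then $\pi$ extends to a representation of $\mathcal S$ by contractions, with $\pi(\tau_v^q)=e^{-iq|\Phi_v|^2}$ for real $v$ and $\Im q\le0$. If $s\mapsto g(s)\in\mathcal S$ is holomorphic, then so is $\pi(g(s))$.
\end{proposition}

\begin{proposition}[\cite{Do,J}]\label{P2}
Let $\gamma:\mathbb R\to\mathbb R$ be $1$-Lipschitz and $\ve>0$. Call an interval $I$ flat if $\gamma$ is within $\ve|I|$ of an affine function on $10I$. The dyadic subintervals of $I_0$ that are not flat have total length at most $C_\ve|I_0|$.
\end{proposition}

\section{\bf A spectral gap estimate}

A \emph{block} is a translate $B\subset\Delta$ of $\{0,1,2,3\}\times\{5,\dots,195\}$. Let $B^+$ consist of its last three slices. Let $B_0,B_1$ be its first two slices, with the two extreme rows removed. With $\mu_1=e^{-L^3}$, define
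$$
T_B=\E\tprod_{x\in B^+}e^{-i\lambda V_x|\Phi_x|^2},\qquad
\chi_{B_i}=\exp\Big(-\mu_1\sum_{x\in B_i}|\Phi_x|^2\Big).
$$

\begin{proposition}\label{P3}
For every $f\in L^2(\mathbb C^J)$,
\be\label{1.1}
\|T_Bf\|^2\le(1+\lambda)\|f\|^2-c\sum_{i=0,1}\langle(1-\chi_{B_i})f,f\rangle .
\ee
\end{proposition}

The first lemma adapts the arguments of Burger, Shalom and Kassabov \cite{Bu,Sh,Ka} for $EL_2(R)\ltimes R^2$. Our generators are close to the identity, so low frequencies have to be excluded.

\begin{lemma}\label{L1}
Let $\sigma$ be a unitary representation of $SL_2(\mathbb R)\ltimes\mathbb R^2$ and $u_1,u_2$ a basis of $\mathbb R^2$. Let $0<|b|\le\frac14$ and
$$
Pu_1=u_1+u_2,\quad Pu_2=u_2,\qquad Qu_1=u_1,\quad Qu_2=u_2+bu_1 .
$$
Put $\beta=2b$ and $R=|\beta|^{-1-\log_2(1/|\beta|)}$. If the unit vector $f$ is moved by at most $\ve$ by each of $P,Q,u_1$, then for $s\in\mathbb R$, $i=1,2$,
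$$
\|\sigma(su_i)f-f\|\le1400\,\ve+2\pi R|s| .
$$
\end{lemma}

\begin{proof}
Write $\|x\|=\dist(x,\mathbb Z)$ for $x\in\mathbb R$. We start with a counting remark. Let $0<\theta\le\frac1{200}$, $p\in\{1,2\}$ and $\|p\alpha\|>\theta/2$. Then for every $\gamma$
\be\label{1.2}
\#\{0\le n<24:\|\gamma+n\alpha\|\le\theta\}\le 24/(p+1).
\ee
This is clear unless two solutions differ by at most $p$. In that case $\|p\alpha\|\le4\theta$, so any two solutions satisfy $|n-n'|\,\|p\alpha\|=\|(n-n')p\alpha\|\le4\theta$. There are then at most $8$ of them.

Let $\nu$ be the spectral measure of $f$ for the translations, $s_1u_1+s_2u_2$ acting by $e^{2\pi i(s_1x+s_2y)}$. The dual actions of $P$ and $Q$ are, up to inversion, $(x,y)\mapsto(x+y,y)$ and $(x,y)\mapsto(x,y+bx)$. Put $\theta_j=2^{-j}/200$ and
$$
h(x)=\min\{j\ge0:\|\beta^jx\|>\theta_j\}\in\mathbb Z_{\ge0}\cup\{\infty\}.
$$
If $h(x)=\infty$, then $|x|\le R$. Indeed, suppose $|x|\ge1$ and let $j$ be maximal with $|\beta^jx|\ge\frac12$. Then $|\beta|/2\le\|\beta^{j+1}x\|\le\theta_{j+1}$. So $2^j\le1/|\beta|$ and $|x|<|\beta|^{-j-1}\le R$.

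Split $Z=\{\min(h(x),h(y))<\infty\}$ into
$$
Z_0=\{h(x)=0\},\quad Z_1=Z\cap\{1\le h(x)\le h(y)\},\quad Z_2=\{h(y)<h(x)\}.
$$
Almost invariance under $u_1$ gives $\nu(Z_0)^{1/2}\le50\ve$.

If $(x+ny,y)\in Z_2$ and $j=h(y)$, then $(x,y)\in Z$ and $\|\beta^jx+n\beta^jy\|\le\theta_j$. By \eqref{1.2} with $p=1$, this happens for at most half of the $n\in[0,24)$. So one of these $24$ translates of $Z_2$ has measure at most $\frac12\nu(Z)$. Each application of $P$ changes the square root of the measure of a set by at most $\ve$. Hence $\nu(Z_2)^{1/2}\le(\frac12\nu(Z))^{1/2}+24\ve$.

If $(x,y+nbx)\in Z_1$ and $j=h(x)$, then $(x,y)\in Z$ and $\|\beta^{j-1}y+n\alpha\|\le\theta_{j-1}$, where $\alpha=\beta^{j-1}bx$ and $\|2\alpha\|>\theta_{j-1}/2$. Now \eqref{1.2} with $p=2$ gives $\nu(Z_1)^{1/2}\le(\frac13\nu(Z))^{1/2}+24\ve$.

Altogether $\nu(Z)^{1/2}\le(\frac56\nu(Z))^{1/2}+61\ve$, and $\nu(Z)^{1/2}\le700\ve$. Outside $Z$ we have $|x|,|y|\le R$. The lemma follows.
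\end{proof}

\noindent{\bf Proof of Proposition \ref{P3}.}
Number the slices of $B$ from $0$ to $3$. Form the vectors $v_x$ with the potential $-\lambda$ on $B^+$ and $0$ elsewhere. Put
$$
a=2\lambda,\qquad \ve=\max_{x\in B^+}\|\pi(\tau_{v_x}^a)f-f\| .
$$
The quantity $\|f\|^2-\|T_Bf\|^2$ is the variance of the random vector whose mean is $T_Bf$. Comparing $V\equiv-1$ with the configurations that differ from it at one site, we get
\be\label{1.3}
\ve^2\le C(\|f\|^2-\|T_Bf\|^2).
\ee

Choose $x=(1,j-1)$, $y=(1,j+1)$, $w=(3,j)$ in $B^+$. By \eqref{0.4}, $\omega(v_x,v_y)=0$ and $\omega(v_w,v_x)=\omega(v_w,v_y)=-t$. Therefore $z=v_x-v_y$ is $\omega$-orthogonal to the symplectic plane $\Pi$ spanned by $v_x,v_w$. For $u\in\Pi$ define $N(u)\xi=\xi+\omega(\xi,u)z+\omega(\xi,z)u$. Direct computation gives
\be\label{1.4}
N(u)N(u')=N(u+u')\tau_z^{\omega(u',u)},\qquad \tau_{v_x}^a\tau_{v_y}^{-a}=N(av_x)\tau_z^{-a},
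\ee
and $gN(u)g^{-1}=N(gu)$ for $g\in SL(\Pi)$. Thus $SL(\Pi)$ and the $N(u)$ generate a group $\mathcal G$ in which $\{\tau_z^s\}$ is central, with quotient $SL(\Pi)\ltimes\Pi$. We claim that
\be\label{1.5}
\|1_{|\Phi_z|>R_1}f\|\le C\ve\quad\text{for some }R_1\le e^{CL^2}.
\ee

Decompose $\pi|_{\mathcal G}$ as a direct integral over the values $\rho$ of $|\Phi_z|^2$. Let $f_\rho$ be a unit vector in a fibre $\pi_\rho$. Let $\ve_\rho$ be the sum of its displacements under $\tau^a_{v_x},\tau^a_{v_y},\tau^a_{v_w}$. The representation $\pi_\rho\otimes\bar\pi_\rho$ factors through $SL(\Pi)\ltimes\Pi$. By \eqref{1.4}, Lemma \ref{L1} applies to $f_\rho\otimes\bar f_\rho$, with displacement $2\ve_\rho$ and
$$
u_1=av_x,\quad u_2=a^2tv_w,\quad P=\tau_{v_w}^a,\quad Q=\tau_{v_x}^a,\quad b=-a^2t^2 .
$$
For $|s|\le(100R)^{-1}$ it follows that $\pi_\rho(N(su_i))f_\rho$ is within $2800\ve_\rho+0.07$ of a unimodular multiple of $f_\rho$. Take the commutator of $N(su_1)$ and $N(s'u_2)$. By \eqref{1.4},
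$$
|e^{-is''\rho}-1|\le4(2800\ve_\rho+0.07)\quad\text{for all }|s''|\le s_1:=2a^3t^2(100R)^{-2}.
$$
Hence $\ve_\rho\ge10^{-4}$ when $\rho\ge\pi/s_1$. Integrating over these $\rho$ proves \eqref{1.5}, since $R\le e^{CL^2}$.

For $\zeta\in\mathbb C$ let $W_v(\zeta)=\exp(2i\Re(\bar\zeta\Phi_v))$. Call $v$ \emph{controlled} if
\be\label{1.6}
\|W_v(\zeta)f-f\|\le C\ve+e^{CL^2}|\zeta|\,\|f\|\quad\text{for all }\zeta .
\ee
The constant $C$ will be increased a bounded number of times. By \eqref{1.5}, $z$ is controlled. The property is preserved by each $\tau_{v_x}^a$, $x\in B^+$. It is also preserved by linear combinations with coefficients $O(1/\lambda)$, because $W_v(\zeta)W_{v'}(\zeta)$ and $W_{v+v'}(\zeta)$ differ by a phase $O(|\zeta|^2|\omega(v,v')|)$. Now $\tau_{v_x}^av-v=a\,\omega(v,v_x)v_x$. So if $v$ is controlled and $|\omega(v,v_x)|\ge t$, then $v_x$ is controlled. Since $\omega(v_{2,j-1},z)=1$, \eqref{0.4} shows that every $v_x$, $x\in B^+$, is controlled.

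For $x\in B_1$ we have $e_x=v_x$. For $x\in B_0$, equation \eqref{0.3} at $x+\mathbf e_1$ expresses $e_x$ as a bounded combination of such vectors. So $e_x$ is controlled for $x\in B_0\cup B_1$. Average the square of \eqref{1.6} over a complex Gaussian $\zeta$ with $\E|\zeta|^2=\mu_1$. This gives
$$
\langle(1-e^{-\mu_1|\Phi_x|^2})f,f\rangle\le C\ve^2+\mu_1e^{CL^2}\|f\|^2 .
$$
Summing over $x$ and using \eqref{1.3}, we obtain \eqref{1.1}.\hfill$\square$

\section{\bf Unique continuation}

The next result is deterministic, and the potential may be complex.

\begin{proposition}\label{P4}
There is $c_0>0$ such that the following holds for large $m$. Let $\psi$ solve \eqref{0.3} on $B(x,m)$ with $|q|\le m^{-2}$. If $|\psi|\le1$ outside a set of at most $m^{1+c_0}$ sites, then $|\psi(x)|\le m^2$.
\end{proposition}

In the two lemmas below we assume only $|q|\le1$. For a unit lattice vector $\mathbf e$, the equation at $x+\mathbf e$ gives a site
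$$
y\in\{x+\mathbf e,\ x+2\mathbf e,\ x+\mathbf e\pm\mathbf e^\perp\}\quad\text{with}\quad|\psi(y)|\ge c|\psi(x)| .
$$
Iterating, we obtain a \emph{path} from $x$ in the direction $\mathbf e$. It is a $1$-Lipschitz graph over that direction, and $|\psi|\ge e^{-Cr}|\psi(x)|$ along its first $r$ steps. The analysis along diagonals in the next proof goes back to \cite{BLMS,DS}.

\begin{lemma}\label{L2}
There is $\ve>0$ such that for large $r$, every solution on $B(x,r)$ and every line $l$ through $x$, some $y\in B(x,r)$ satisfies $\dist(y,l)\ge\ve r$ and $|\psi(y)|\ge e^{-Cr}|\psi(x)|$.
\end{lemma}

\begin{proof}
Take $x=0$ and $b=[\ve_1r]$ with $\ve_1$ small. Suppose first that $|\psi(n,j)|\le1$ whenever $|n+j|\ge b$. With $u_s(n)=\psi(n,s-n)$, equation \eqref{0.3} reads
\be\label{2.1}
u_{s+1}(n+1)+tu_{s+1}(n)+u_{s-1}(n-1)+tu_{s-1}(n)=(E-q)u_s(n).
\ee
Fix $t<\rho<1$ and put $M(n)=\max\{|u_s(n')|:|s|\le b,\ |n'-n|\le1\}$. We claim that
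\be\label{2.2}
M(n')\le C^b(\rho^{|n-n'|}M(n)+1)\quad\text{for }|n|,|n'|\le r/2 .
\ee
For $n'>n$, view \eqref{2.1} as a recursion for $u_{s+1}$ in the direction of increasing $n$. It contracts by the factor $t$. So a bound $A(\rho^{n'-n}M(n)+1)$ for $u_{s-1}(n')$ and $u_s(n')$, $n'\ge n-1$, with $A\ge1$, implies the same bound for $u_{s+1}$ with $CA$ in place of $A$. Start from $s=-b$. For $n'<n$, solve instead for $u_{s-1}$ in the direction of decreasing $n$, starting from $s=b$. This recursion also contracts by $t$, and \eqref{2.2} follows.

Choose $\ve_1$ so that $C^b\rho^{[r/2]}\le\frac12$. Applying \eqref{2.2} from $0$ to $[r/2]$ and back gives $M(0)\le2C^b$. By homogeneity, every solution therefore has a site $y$ with $|y_1+y_2|\ge b$ and $|\psi(y)|\ge e^{-Cr}|\psi(0)|$. By symmetry the same holds for the other diagonal.

This proves the lemma if $l$ makes an angle at most $\ve_1/10$ with a diagonal. Otherwise one of the four sectors bounded by the diagonals makes an angle at least $\ve_1/10$ with $l$, and we follow a path in that sector.
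\end{proof}

A connected set that is nowhere flat has dimension larger than one \cite{BJ}. We need the following discrete form of this principle.

\begin{lemma}\label{L3}
There is $c_1>0$ such that for every solution on $B(x,r)$, at least $cr^{1+c_1}$ sites $y\in B(x,r)$ satisfy $|\psi(y)|\ge e^{-Cr}|\psi(x)|$.
\end{lemma}

\begin{proof}
Let $D$ be a large constant and $R=Dr$. For a solution on $B(x,R)$ we shall find $2D$ sites of $B(x,R/2)$ which are $3r$-separated and satisfy $|\psi|\ge e^{-CR}|\psi(x)|$, with $C$ independent of $D$. Iterating this over the scales $D^i$ proves the lemma with $c_1=\log2/\log D$, since the losses in the exponent form a geometric series.

Take $x=0$. The paths in the directions $\pm\mathbf e_1$ form the graph $\Gamma$ of a $1$-Lipschitz function over $[-R/2,R/2]$. Let $I\subset[0,R/20]$ be a dyadic interval with $|I|\ge C_1r$, where $C_1$ is large. Suppose $I$ is flat with parameter $\ve/10$, where $\ve$ is as in Lemma \ref{L2}. Apply that lemma with radius $|I|$, at a vertex $x_I$ of $\Gamma$ above the middle of $I$, to the line parallel to the approximating one. We get a site at distance between $\ve|I|/2$ and $2|I|$ from $\Gamma$.

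From this site follow a path of length $\ve|I|/10$. It contains $c|I|/r$ sites that are $3r$-separated. They lie within $3|I|$ of $x_I$, their distance from $\Gamma$ is comparable to $|I|$, and $|\psi|\ge e^{-CR}|\psi(0)|$ there. A ball of radius $3r$ thus meets these paths for only boundedly many $I$. By Proposition \ref{P2}, the number of separated sites obtained is at least
$$
\frac cr\sum_{I\text{ flat}}|I|\ge cD(\log D-C)\ge2D .\qedhere
$$
\end{proof}

\noindent{\bf Proof of Proposition \ref{P4}.}
Take $x=0$. Define $\kappa(\theta)\in(0,\pi)$ by $2\cos\kappa(\theta)=E-2t\cos\theta$. Our restriction on $E$ gives $\sin\kappa\ge c$. For $q=0$, the slice $n$ of a solution is obtained from the slices $n+l$ and $n+l+1$ by the Fourier multipliers $\sin((l+1)\kappa)/\sin\kappa$ and $-\sin(l\kappa)/\sin\kappa$. These are bounded. The function $\kappa$ is analytic, periodic and not constant. So by van der Corput's lemma their kernels are $O(l^{-\alpha})$ for some $0<\alpha<1$, uniformly in $E$. For $l\le m$, Duhamel's formula shows that the potential changes these operators by $O(1/m)$ in norm. Hence
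\be\label{2.3}
\psi(y)=\sum_{y'}\mathcal K(y,y')\psi(y'),\qquad|\mathcal K|\le Cl^{-\alpha},
\ee
where $y'$ runs over the slices $y_1+l$, $y_1+l+1$ and $|y_2'-y_2|\le l$.

Let $S=\{|\psi|>1\}$ and $c_0=\min(\alpha/8,c_1/4)$. Suppose $|\psi(0)|>m^2$. Call a pair of consecutive slices \emph{thin} if it has at most $m^{2c_0}$ points of $S$. At most $2m^{1-c_0}$ pairs are not thin. We can therefore choose $\sqrt m/10$ thin pairs with $\sqrt m\le n\le m/4$, at mutual distances at least $\sqrt m$. Applied with $y'$ in the next chosen pair, \eqref{2.3} gives
$$
|\psi(y)|\le Cm^{-\alpha/4}\max_{y'}|\psi(y')|+Cm .
$$
So $|\psi|$ at least doubles from one pair to the next. We reach a site of $B(0,m/3)$ where $|\psi|\ge2^{\sqrt m/10}$.

By \eqref{2.3} again, each pair of consecutive slices with $m/3<n<m/2$ contains a site of $B(0,0.9m)$ where $|\psi|\ge 2^{\sqrt m/10}/Cm$. Apply Lemma \ref{L3} with $r=m^{1/3}$ at $cm/r$ of these sites, chosen with disjoint balls. It gives $|S|\ge cm^{1+c_1/3}$, a contradiction.\hfill$\square$

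\section{\bf Smoothing estimates}

Set
\be\label{3.1}
m=[\lambda^{-1/10}],\qquad\mu=e^{-L^4},\qquad k=[mL^4],\qquad K=mL^5 .
\ee
The \emph{cells} are the translates of $[0,m)^2$ by $m\mathbb Z^2$. The \emph{perimeter} $\Sigma_a$ of a cell $a$ consists of its sites having a neighbour outside $a$. For a function of $s\ge0$ define the finite difference
$$
\mathcal Rf=\sum_{i=0}^k(-1)^i\binom kif(i\mu).
$$
To the cell $a=[0,m)^2$ we attach the triangle
$$
\Delta_a=\{(n,j):n\ge-2m,\ n+|j|\le6m\}\supset[-2m,3m]^2,
$$
and to the other cells its translates. Fix numbers $\eta_x\in[0,\lambda]$ that vanish outside the perimeters of cells, and put
\be\label{3.2}
q_x=\lambda V_x-i\eta_x-is1_{\Sigma_a}(x),\qquad
\mathcal T_a(V,s)=\tprod_{x\in\Delta_a}e^{-iq_x|\Phi_x|^2}.
\ee

\begin{proposition}\label{P5}
Let $S\subset\Delta_a$, $V^S=\prod_{x\in S}V_x$, and let $p\ge0$ be an integer. Then
$$
\big\|\mathcal R\,\E[V^Ss^p\,\mathcal T_a(V,s)]\big\|\le C^{|S|}e^{-cK}.
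$$
\end{proposition}

What matters is that $K$ is much larger than $m\log\frac1\mu$. We first restate Proposition \ref{P3} in a multiplicative form.

\begin{lemma}\label{L4}
Let $M_i(w)=\chi_{B_i}+e^w(1-\chi_{B_i})$. There is a constant $0<w_0<1$ such that $\|T_BM_1(w)M_0(w)\|\le1+\lambda$ for complex $|w|\le w_0$.
\end{lemma}

\begin{proof}
Put $A_i=(1-\chi_{B_i})^{1/2}$ and $u=e^w-1$, so that $M_i=1+uA_i^2$. Let $f_1=M_0f$ and $f_2=M_1f_1$. For small $u$,
\begin{gather*}
\|f_2\|^2\le\|f\|^2+3|u|(\|A_0f\|^2+\|A_1f_1\|^2),\qquad\|A_1f_1\|\le2\|A_1f_2\|,\\
\|A_0f\|\le2\|A_0f_1\|\le2\|A_0f_2\|+2|u|\,\|A_1f_1\| .
\end{gather*}
Hence $\|f_2\|^2\le\|f\|^2+C|u|(\|A_0f_2\|^2+\|A_1f_2\|^2)$. Now apply \eqref{1.1} to $f_2$.
\end{proof}

\noindent{\bf Proof of Proposition \ref{P5}.}
Let $a=[0,m)^2$. Consider the translates of $\{0,\dots,3\}\times\{5,\dots,195\}$ by $(10i,100i+200i')$, $i,i'\in\mathbb Z$. We use those that lie in $[-2m,3m]^2$ and meet no perimeter. For each of them, insert $1=\chi_{B_i}+(1-\chi_{B_i})$ into $\mathcal T_a$ at the slice of $B_i$, $i=0,1$. Expanding gives $\mathcal T_a=\sum_X\mathcal T_X$, where $X$ is the family of sets $B_i$ at which $1-\chi_{B_i}$ is chosen. Each $\mathcal T_X$ is a contraction for $s\ge0$. There are at most $e^{rL}$ families with $|X|=r$.

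We separate large and small $X$ by the Gaussian distribution function
$$
\Theta(r)=\frac1{2\pi i}\int_{\Re w=1}e^{w(r-2K)+Kw^2}\,\frac{dw}w .
$$
It satisfies $0\le\Theta\le1$, and $1-\Theta(r)\le e^{-(r-2K)^2/4K}$ for $r\ge2K$.

\medskip
\emph{The part with weight $\Theta(|X|)$.} Fix $0\le s\le k\mu$ and put
$$
Z(w)=\sum_Xe^{w|X|}\,\E[V^S\mathcal T_X].
$$
This is the average of $V^S$ times the product \eqref{3.2} with the factors $M_i(w)$ inserted. In particular $\|Z(w)\|\le1$ for $\Re w\le0$. We claim that
\be\label{3.3}
\|Z(w)\|\le2C^{|S|}\quad\text{for }|w|\le w_0 .
\ee
Fix $V$ outside the sets $B^+$, and look at the four slices $10i,\dots,10i+3$. The \emph{block factors} are the $M_i(w)$ and the factors at the sites of the sets $B^+$. By \eqref{0.4}, factors on adjacent slices and different rows commute. So the other factors on the first two slices may be placed before all block factors, and those on the last two slices after them. These other factors are contractions. Factors from different blocks commute, again by \eqref{0.4}. After averaging, a block contributes $T_BM_1M_0$ if $B^+\cap S=\emptyset$, and an operator of norm at most $C$ otherwise. Lemma \ref{L4} now gives \eqref{3.3}, because $\lambda m^2$ is small.

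Deform the contour to the right half of the circle $|w|=w_0$, together with the two rays $\Re w=0$, $|w|\ge w_0$. On this contour $\Re(w^2-2w)\le-|w|^2$. Hence
\be\label{3.4}
\Big\|\sum_X\Theta(|X|)\,\E[V^S\mathcal T_X]\Big\|\le C^{|S|+1}e^{-w_0^2K}.
\ee
Applying $\mathcal R$ costs at most $2^k$, which is harmless since $k\le K/L$.

\medskip
\emph{The part with weight $1-\Theta(|X|)$.} The terms with $|X|>100KL$ contribute at most
$$
2^k\sum_{r>100KL}e^{rL-r^2/16K}\le e^{-K}.
$$
Let $|X|\le100KL$, fix $V$, and expand the factors $1-\chi_{B_i}$. In total we obtain at most $e^{CmL^7}$ operators $\pi(g(s))$. Here $g(s)=\tprod\tau_{e_x}^{\tilde q_x}$, and $\tilde q$ is obtained from $q$ by subtracting $i\mu_1$ on the set
$$
Y=\bigcup_{B_i\notin X}B_i
$$
and on some of the sets in $X$. We show that
\be\label{3.5}
g(s)\in\mathcal S\quad\text{for all complex }|s|\le\rho:=\mu_1m^{-6}.
\ee
Let $\psi$ be the solution with potential $\tilde q$ and complex Cauchy data $\xi$. Following the factors of $g(s)$ one at a time, we find
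\begin{align}\label{3.6}
i\omega(\overline{g\xi},g\xi)-i\omega(\bar\xi,\xi)&=-2\sum_x\Im\tilde q_x\,|\psi(x)|^2\\
&\ge2\mu_1\sum_Y|\psi|^2-2|s|\sum_{\Sigma_a}|\psi|^2 .\nonumber
\end{align}

The blocks are staggered. Hence each site $y\in[-m,2m]^2$ at distance more than $300$ from all perimeters lies in the domain determined by $B_0\cup B_1$, for one of our blocks within distance $300$ of $y$. If neither $B_0$ nor $B_1$ is in $X$, then $|\psi(y)|\le C\max_Y|\psi|$. This bound therefore holds on $[-m,2m]^2$ outside a set of at most $C(m+|X|)\le m^{1+c_0}$ sites. Since $|\tilde q|\le m^{-2}$, Proposition \ref{P4} gives $|\psi|\le Cm^2\max_Y|\psi|$ on $\Sigma_a$. So \eqref{3.6} is nonnegative, which proves \eqref{3.5}.

By Proposition \ref{P1}, $s^p\pi(g(s))$ is holomorphic and of norm at most $1$ for $|s|<\rho$. Since $k\mu<\rho/2$, Cauchy's estimate gives
$$
\|\mathcal R[s^p\pi(g(s))]\|\le\mu^k\,k!\,(2/\rho)^k\le e^{-mL^8/2}.
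$$
This outweighs the number $e^{CmL^7}$ of terms and completes the proof.\hfill$\square$

\section{\bf Boundedness of the density of states}

Let $\Omega$ be a large square made of cells, centred near $o=(0,0)$. Note that $o$ lies on the perimeter of its cell $a_0$. Distances between cells are measured in the sup norm, in units of $m$. The outer $11$ layers of cells of $\Omega$ form the \emph{frame}. For $s_a\ge0$ put
$$
G=\Big(H_\Omega-E-i\sum_as_a1_{\Sigma_a}\Big)^{-1}(o,o),
$$
where $H_\Omega$ is the restriction of $H$ to $\Omega$, and $s_a=\mu$ throughout for cells of the frame. The inverse exists for every real $E$. Indeed, a null vector vanishes on the first slice of $\Omega$, and hence everywhere by \eqref{0.3}. We shall prove that, when $s_a=0$ outside the frame,
\be\label{4.1}
|\E G|\le2^k\mu^{-1}+1
\ee
uniformly in $\Omega$ and in $|E|\le2-2t-\delta$.

This implies the Theorem. As a function of $E$, $\E G$ is the Stieltjes transform of the probability measure $\frac1\pi\Im\E G\,dE$. As $\Omega\to\mathbb Z^2$, it converges in the upper half plane to the Stieltjes transform of $d\mathcal N$. So the measures converge weakly, and \eqref{0.2} follows from \eqref{4.1} and \eqref{3.1}.

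\medskip
\noindent{\bf Proof of \eqref{4.1}.}

\emph{Step 1. Expansion.} For each cell $a$ outside the frame, write evaluation at $s_a=0$ as $\mathcal R_a+\mathcal A_a$, where $\mathcal R_a$ is $\mathcal R$ acting on $s_a$. The functional $\mathcal A_a$ involves only values $s_a\in[\mu,k\mu]$. Both functionals have total variation at most $2^k$. Expand the product over all cells. The terms containing $\mathcal A_{a_0}$ sum to $\mathcal A_{a_0}\E G$. This is at most $2^k/\mu$ in modulus, since $|G|\le1/s_{a_0}$.

For the other terms, let $U$ be the set of $\mathcal R$-cells connected to $a_0$ through $\mathcal R$-cells by steps of length at most $11$. Let $\partial U$ be the set of the other cells within distance $11$ of $U$ that are not in the frame. Resumming over all remaining cells gives
\be\label{4.2}
\E G=\mathcal A_{a_0}\E G+\sum_U\ \prod_{a\in U}\mathcal R_a\prod_{a\in\partial U}\mathcal A_a\ \E G .
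\ee
There are at most $C^N$ sets $U$ with $|U|=N$. It suffices to bound the term of such a set by $e^{-cKN}$.

Let $\Lambda$ be the union of the cells within distance $10$ of $U$. Let $\partial\Lambda$ be the set of its sites having a neighbour outside $\Lambda$. Call a site \emph{absorbing} if it lies on a perimeter with $s_a\ge\mu$. In the term under consideration, all sites of $\partial\Lambda$ and all their neighbours outside $\Lambda$ are absorbing.

\medskip
\emph{Step 2. Reduction to a bounded observable.} Let $\psi$ be the column of the resolvent at $o$, so that $G=\psi(o)$. Taking imaginary parts gives $\mu|\psi(x)|^2\le|G|$ at absorbing sites. If $x\in\Lambda$ is not absorbing, then $x-\mathbf e_1\in\Lambda$, and the equation at $x-\mathbf e_1$ expresses $\psi(x)$ through earlier sites that are in $\Lambda$ or absorbing. We use this up to the slice of $o$, so the source at $o$ does not enter. As $\Lambda$ meets at most $CmN$ slices, we get $|G|\le C^{mN}(|G|/\mu)^{1/2}$. Thus $|G|\le C^{mN}/\mu$.

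For $s_0>0$ we have $|1-is_0G|\ge1$ and
$$
G=\frac1{is_0}\Big(\frac1{1-is_0G}-1\Big)-\frac{is_0G^2}{1-is_0G}.
$$
The functional $\mathcal R_{a_0}$ annihilates constants. Suppose we know that
\be\label{4.3}
\Big|\prod_{a\in U}\mathcal R_a\prod_{a\in\partial U}\mathcal A_a\ \E\frac1{1-is_0G}\Big|\le e^{-c_2KN}\quad\text{for }0<s_0\le\lambda/2,
\ee
with a constant $c_2>0$. Then the term of $U$ in \eqref{4.2} is at most $s_0^{-1}e^{-c_2KN}+s_0e^{CmL^4N}$. The choice $s_0=e^{-c_2KN/2}$ gives the required bound. It remains to prove \eqref{4.3}.

\medskip
\emph{Step 3. Removing the exterior.} Choose $U'\subset U$ with $|U'|\ge N/400$, all of whose cells are congruent modulo $20$. Fix $s_a$ for $a\notin U'$, at the cost of a factor $2^{CkN}$. Fix also $V$ outside the triangles $\Delta_a$, $a\in U'$. These triangles are disjoint and lie in $\Lambda\setminus\partial\Lambda$. By the Schur complement formula,
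$$
G=A^{-1}(o,o),\qquad A=H_\Lambda-E-i\sum_{a\subset\Lambda}s_a1_{\Sigma_a}+M .
$$
The matrix $M$ is supported on $\partial\Lambda$, satisfies $\Im M\le0$, and depends only on what we have fixed. It involves the exterior resolvent only between absorbing sites, so $\|M\|\le C/\mu$. We use the Gaussian representation familiar from the supersymmetric method (cf.\ \cite{CK}),
\be\label{4.4}
\frac1{1-is_0G}=\det(iA)\int_{\mathbb C^\Lambda}e^{-i\phi^*A\phi-s_0|\phi_o|^2}\prod_{x\in\Lambda}\frac{d\phi_x}\pi .
\ee
To justify this, first replace $E$ by $E+i\eta$. Then let $\eta\downarrow0$ along a sequence for which $M$ converges. The bound on $M$ is uniform in $\eta$, and the operator form of the integral in Step 5 passes to the limit by strong convergence.

\medskip
\emph{Step 4. The determinant.} Replace $\lambda V_x$ by complex variables $|q_x|\le m^{-2}$, and allow complex $|s_a|\le1$. Then $A=A_0+q+\Xi$. Here $A_0$ is the direct sum of the free operators $H|_{\lambda=0}-E$ on the cells of $\Lambda$. The matrix $\Xi$ has rank $r\le CmN$ and norm at most $C/\mu$. Weyl's inequalities for singular values give
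$$
|\det A|\le(Cm^2/\mu)^r\prod_{\sigma}(|\sigma|+m^{-2}),
$$
where $\sigma$ runs over the eigenvalues of $A_0$. We have $|\sigma|+m^{-2}\le(1+\frac1m)|\sigma+\frac im|$. For one cell and one transverse mode $\theta$, the product of the numbers $|\sigma+\frac im|$ is $|\sin((m+1)\kappa)/\sin\kappa|$, with $2\cos\kappa=E-2t\cos\theta-\frac im$. This is at most $C$ by our restriction on $E$. Hence $|\det A|\le e^{CmL^4N}$.

The determinant is affine in each $q_x$ and has degree at most $4m$ in each $s_a$. By Cauchy's estimates,
\be\label{4.5}
\det(iA)=\sum_{S\subset\Lambda}\sum_{(p_a)}d_{S,p}\,V^S\prod_{a\in U'}s_a^{p_a},\qquad|d_{S,p}|\le e^{CmL^4N}(\lambda m^2)^{|S|}.
\ee
Since $|\Lambda|\le Cm^2N$ and $\lambda m^4\le1$, it follows that
\be\label{4.6}
\sum_{S,p}C^{|S|}|d_{S,p}|\le e^{C'mL^4N}.
\ee

\medskip
\emph{Step 5. The integral.} Put $Q=\frac\mu2+iM$ on $\mathbb C^{\partial\Lambda}$. The function $e^{-\phi^*Q\phi}$ is the Fourier transform of a complex Gaussian measure of total variation
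$$
|\det Q|/\det\Re Q\le(C/\mu^2)^{|\partial\Lambda|}\le e^{CmL^4N}.
$$
At this cost we replace it by a product of linear phases $e^{2i\Re(\bar\zeta_x\phi_x)}$, $x\in\partial\Lambda$. A factor $e^{-\mu|\phi_x|^2/2}$ remains available at each site of $\partial\Lambda$.

The integral can now be computed slice by slice. Each maximal segment of a row in $\Lambda$ carries a copy of $L^2(\mathbb C)$. There are at most $CmN$ segments, and they begin and end on $\partial\Lambda$. We regard the Gaussians at their ends as initial and final vectors, of norm $\mu^{-1/2}$. A bond along a row acts by the unitary operator \eqref{0.5}. All other factors act as multiplications by functions of modulus at most $1$.

Group the slices into slabs of length $20m$, so that each $\Delta_a$, $a\in U'$, has its base on the first slice of a slab. Triangles in the same slab have disjoint bases. Each $\Delta_a$ contains the backward light cone of each of its sites within the slab. So its factors $e^{-iq_x|\phi_x|^2}$ can be commuted to the beginning of the slab, one slice after another. They pass only through the free evolution and through operators with which they commute, and so become $e^{-iq_x|\Phi_x|^2}$. Their product is the operator $\mathcal T_a(V,s_a)$ of \eqref{3.2}, with $\eta_x$ accounting for $s_0$ and for the other perimeters.

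The integral is thus a matrix element of a product of contractions in which each $\mathcal T_a$, $a\in U'$, occurs once. No other factor depends on $s_a$ or on $V|_{\Delta_a}$. For each monomial in \eqref{4.5}, the expectation and the functionals $\mathcal R_a$ therefore act on the operators $\mathcal T_a$ separately. By Proposition \ref{P5} and \eqref{4.6}, the left side of \eqref{4.3} is at most
$$
e^{CmL^4N}\,e^{-cKN/400}.
$$
As $K=mL^5$, this proves \eqref{4.3} for small $\lambda$, and hence the Theorem.\hfill$\square$

\section{\bf Further comments}

1. The restriction on the energy enters in \eqref{2.3} and in Step 4. It means that every transverse mode propagates in the $n$-direction. If some modes are evanescent, the determinant of a cell has size $e^{cm^2}$, which the gain in Proposition \ref{P5} does not cover. The assumption $t<1$ is needed also in Lemma \ref{L2}, since for $t=1$ and $q=E$ there are solutions supported on a single diagonal.

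2. Proposition \ref{P3} extends to $\mathbb Z^d$ with the same proof. What is missing for $d\ge3$ is an analogue of Proposition \ref{P4}, in which the number of exceptional sites would have to exceed the surface $m^{d-1}$ of a cell.

3. The relation \eqref{1.4} involves three rows, and the frequency $R_1$ above which the gap takes effect tends to infinity as $t\to0$. So our argument gives no information at $t=0$. In particular it does not yield the restricted spectral gap for $SL_2(\mathbb R)$ without arithmetic assumptions that is conjectured in \cite{B2}.

4. It is natural to expect $\mathcal N$ to be smooth in the range of the Theorem. Derivatives in $E$ involve products of Green's functions at distant sites, and the expansion \eqref{4.2} gives no decay for their averages.

\end{document}
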